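# On Sarnak's density conjecture for arbitrary congruence subgroups of linear, unitary and hyperbolic groups

Claude

*Autonomous unpublished manuscript*

Let $F$ be a number field and let $G$ be an anisotropic, simply connected, absolutely almost simple group over $F$. Write $\mathbf G$ for its restriction of scalars to $\mathbb Q$. Fix a finite set $S$ of places of $\mathbb Q$, containing $\infty$, such that $G_S=\prod_{v\in S}\mathbf G(\mathbb Q_v)$ is not compact. Fix also a compact open subgroup $K$ of $\mathbf G(\mathbb A^S)$. Each open subgroup $H\subset K$ gives a cocompact lattice $\Gamma_H=\mathbf G(\mathbb Q)\cap H$ of $G_S$, of index $V=[K:H]$ in $\Gamma_K$. These are all the congruence subgroups of $\Gamma_K$. We write $m(\pi,\Gamma_H)$ for the multiplicity of an irreducible unitary representation $\pi$ in $L^2(\Gamma_H\backslash G_S)$.

To explain the question, recall the starting point of Mœglin and Waldspurger [MW]. If the Ramanujan conjecture holds, the local components of the discrete spectrum of $GL(n)$ are products of representations $Sp(b,St(a,\rho))$, and they are non-tempered as soon as some $b$ exceeds $1$. The computation of twisted traces in [MW], together with Arthur's work [Ar], describes the corresponding packets of classical groups. This says which non-tempered representations should occur. It does not say how often they occur, nor what survives without the Ramanujan conjecture.

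Sarnak's density conjecture answers both questions. Let $p(\pi)$ be the infimum of the $p\ge2$ such that the coefficients of $\pi$, for vectors finite under a maximal compact subgroup, lie in $L^p(G_S)$. Call a set $\mathcal A$ of irreducible unitary representations *bounded* if their infinitesimal characters are bounded and each contains one of finitely many given types of a maximal compact subgroup. Every relatively compact subset of the unitary dual is bounded. The conjecture, in the form stated by Golubev and Kamber [GK, §1], is that
$$\sum_{\pi\in\mathcal A,\ p(\pi)\ge p}m(\pi,\Gamma_H)\ll_{\mathcal A,\varepsilon}V^{2/p+\varepsilon}\tag{1}$$
for every $H$. For a single $\pi$ and principal congruence subgroups, this is the conjecture of Sarnak and Xue [SX].

Our main result, the theorem of 6.3, is that **(1) holds for every congruence subgroup** in the two following cases.

**(A)** $G$ is of type $A_{n-1}$, inner or outer, and $S$ is arbitrary.

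**(H)** $F$ is totally real, $S=\{\infty\}$, the group $G_S$ is the product of $\mathrm{Spin}(N-1,1)$ and a compact group, and $G$ is not a triality form of $D_4$. We may suppose $N=5$ or $N\ge7$, the other hyperbolic groups being of type $A$.

This covers all cocompact arithmetic lattices in $SL_n(\mathbb R)$, $SL_n(\mathbb C)$, $SL_n(\mathbb H)$ and $SU(p,q)$, and all compact arithmetic real hyperbolic manifolds except those coming from triality. The proof is unconditional and does not use Arthur's classification. It does not treat the other types, or non-uniform lattices.

Sarnak and Xue proved their conjecture for $SL_2(\mathbb R)$ and $SL_2(\mathbb C)$, and obtained five sixths of the expected saving for $SU(2,1)$. Products of groups $SL_2$ are treated in [FHMM]. The Kuznetsov formula gives density theorems for spherical representations and for three families of subgroups of $SL_n(\mathbb Z)$: see [Bl], [As], [AB] and [ABN], the last of which also reaches certain compact inner forms. Endoscopy gives bounds for cohomological representations of unitary groups at principal level ([MS], [DG]). For arbitrary $H$, the known result is a power saving with an unspecified exponent ([ABB], [FL]; see [GK, §2]). Estimates of the form (1) are deduced from a lattice point count in [GK], for a single $\pi$ or for $p$-adic groups, and in [Lu] for spherical representations. We prove the count, and we deduce (1) for all bounded sets.

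Here is the method. As in [FLN], we arrange the geometric side of the trace formula as a sum over characteristic polynomials, which are the lattice points of a box. The orbital integrals of $1_H$ cannot be computed for a general $H$. Instead we attach to $H$, at each prime, a lattice $\Lambda$ in the Lie algebra, and we record the position relative to $\Lambda$ of the flag of eigenspaces of an element. This gives one number $\nu_\alpha$ for each root. These numbers control three things at once: the size of the orbital integral, the modulus of the congruences imposed on the characteristic polynomial, and the index of $H$. The three estimates combine to give exactly the conjectured exponent.

Section 2 attaches $\Lambda$ to $H$. Section 3 gives the tools for passing from tangent lattices to volumes and to point counts. The use of Bézout's theorem there goes back to Oesterlé [Oe], and 3.3 is an ultrametric form of an idea of Yomdin [Yo]. Section 4 contains the trace formula, section 5 the local inequalities, and section 6 the conclusion.

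## 1. Definitions and general notation

### 1.1 Balls

Over an algebraic closure, $\mathbf G$ is a product of copies of $SL_n$ or $\mathrm{Spin}_N$, indexed by the embeddings $\iota$ of $F$. We call them its factors. For $g\in G_S$, let $\|g\|$ be the product over $v\in S$ of the operator norms of $g_v$ in the irreducible representation $V_\rho$ of $\mathbf G$ whose highest weight is the half-sum of the positive roots. Put $B(X)=\{g:\|g\|\le X\}$. The Cartan decomposition gives
$$\|g^{-1}\|\asymp\|g\|,\qquad \operatorname{vol}B(X)\ll X^{2+\varepsilon},\qquad \|g\|^{-1}\ll\Xi(g)\ll\|g\|^{-1+\varepsilon},$$
where $\Xi$ is Harish-Chandra's function. Let $\mathcal N(H,X)$ be the mean value, over $x\in\Gamma_H\backslash G_S$, of the number of $\gamma\in\Gamma_H$ with $x^{-1}\gamma x\in B(X)$.

### 1.2 Conventions on constants and lattices

Fix a small $\varepsilon>0$. Constants may depend on $G,S,K,\varepsilon$, but never on $H$, on $X$ or on a prime. The word "bounded", applied to a number, has the same meaning. We write $A\preccurlyeq B$ for $A\ll V^{O(\varepsilon)}B$, where the constant in the exponent is independent of $\varepsilon$.

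The letter $\ell$ denotes a prime. Let $\mathfrak o$ be the ring of integers of $\overline{\mathbb Q}_\ell$, and normalize $\operatorname{val}(\ell)=1$. For $a\in\mathbb Q$, write $\ell^a$ for any element of valuation $a$. We give $\mathbf G$ and its Lie algebra $\mathfrak g$ their Chevalley structures over $\mathfrak o$. For an $\mathfrak o$-lattice $\Lambda$, let $\operatorname{cov}\Lambda$ be the valuation of its determinant relative to the standard lattice.

We choose a large constant $\ell_0$. *Relations between valuations or between lattices are exact for $\ell>\ell_0$, and hold up to a bounded error for $\ell\le\ell_0$.* This costs only a constant factor, and we shall not repeat it.

### 1.3 The measure on a conjugacy class

Let $z$ be an element of the standard torus whose centralizer is the Levi subgroup $L$ of a parabolic $P=LU$. Its conjugacy class is $O=\mathbf G\times^PUz$. In the coordinates $x=\bar u\,uz\,\bar u^{-1}$, with $\bar u$ in the opposite radical $\bar U$, put
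$$\Omega=\delta_P(z)^{-1/2}\,d\bar u\,du,\qquad \delta_P(z)=\det(\operatorname{Ad}z\,|\,\mathfrak u).$$
This form is invariant. Up to a constant depending only on $L$, its square is $D(z)=\det(1-\operatorname{Ad}z\,|\,\mathfrak g/\mathfrak l)$ times the square of the Killing volume form of $\mathbf G/L$. So, when $O$ is defined over $\mathbb Q$, the measures $|\Omega|$ on the sets $O(\mathbb Q_v)$ give the usual normalized orbital integrals, and the normalizing factors obey the product formula. All volumes on $O$ refer to $|\Omega|$.

## 2. The congruence subgroups

Embed $\mathbf G$ in some $GL_M$ over $\mathbb Q$. Let $K_\ell$ and $\mathfrak g_\ell$ be the sets of integral matrices in $\mathbf G(\mathbb Q_\ell)$ and $\mathfrak g(\mathbb Q_\ell)$. At the cost of a bounded index, we suppose $H\subset\prod K_\ell$.

**Lemma.** *There exist a subgroup $H'\subset H$ of index $\preccurlyeq1$, a finite set $\mathcal P$ of primes outside $S$ containing those $\le\ell_0$, integers $e_\ell\ge1$ with $\prod_{\mathcal P}\ell^{e_\ell}\ll V^{O(1)}$, and a subgroup $H^+=\prod H_\ell^+$ of $H'$ with $H^+_\ell=K_\ell$ outside $\mathcal P$, having the following properties.*

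*(i) $H'$ is neat and its components lie in $\mathbf G(\mathfrak o)$.*

*(ii) The elements of $H'$ with given characteristic polynomials at the primes of $\mathcal P$ lie in $\preccurlyeq1$ cosets of $H^+$.*

*(iii) For $\ell\in\mathcal P$ there is a lattice $\ell^{e_\ell}\mathfrak g_\ell\subset\Lambda_\ell\subset\mathfrak g_\ell$, of index $\ell^{d(\ell)}$, with $[K_\ell:H^+_\ell]\ll\ell^{d(\ell)}$.*

*(iv) For $\ell\in\mathcal P$ there is a polynomial map $\Phi:\mathbb A^b\to\mathrm{Mat}_M$ over $\mathbb Z_\ell$, with $b$ and the degree bounded, such that $H_\ell^+\subset\Phi(\mathbb Z_\ell^b)$. For $t,\delta\in\mathfrak o^b$, the matrix $\Phi(t)$ is invertible, and $\Phi(t)^{-1}d\Phi_t(\delta)$ belongs to $\Lambda_\ell\otimes\mathfrak o$ whenever it belongs to $\mathfrak g$.*

The exponent $O(1)$ is independent of $\varepsilon$. In particular $\prod_{\mathcal P}Ce_\ell^C\ell^{\varepsilon}\preccurlyeq1$ for any constant $C$. We shall use this constantly.

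The level $\prod\ell^{e_\ell}$ of a congruence subgroup is bounded by a power of its index ([LS, §6.1]). Let $\mathcal P$ consist of its prime divisors and of the primes $\le\ell_0$ outside $S$. Call $\ell\in\mathcal P$ *deep* if $\ell\le\ell_0$ or $e_\ell>1/\varepsilon$, and *shallow* otherwise. For deep $\ell$ put $m_\ell=m_0+\lceil\varepsilon e_\ell\rceil$, where $m_0\ge2$ is fixed large enough for (i), and increase $e_\ell$ to at least $m_\ell$.

For shallow $\ell$, apply the theorem of Larsen and Pink [LP] to the image of $H$ in $GL_M(\mathbb F_\ell)$. It gives normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ such that $\Gamma_1$ has bounded index, $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $\ell$, $\Gamma_2/\Gamma_3$ is abelian of order prime to $\ell$, and $\Gamma_3$ is an $\ell$-group. Let $H'$ consist of the elements of $H$ that are $\equiv1\bmod\ell^{m_\ell}$ at the deep primes and reduce into $\Gamma_1$ at the shallow ones. It is normal, of index $\preccurlyeq1$.

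For shallow $\ell$, let $\chi_\ell$ be the tuple of determinants of the composition factors of $\overline{\mathbb F}_\ell^M$ under $\Gamma_1$. On each factor, $\Gamma_2$ acts by scalars. Indeed its eigenspaces are permuted by $\Gamma_1/\Gamma_2$, which is generated by elements of order $\ell>M$. So the composition factors of $\ker\chi_\ell$ are copies of $\mathbb Z/\ell$, groups of Lie type in characteristic $\ell$, and "small" cyclic groups whose orders have product at most $M^M$.

Let $H^1\subset H'$ be the common kernel of the $\chi_\ell$, and let $B_\ell$ be its projection to $K_\ell$. By subnormality, the composition factors of $B_\ell$ are of the same three kinds. Let $H_\ell^+$ be the subgroup generated by the pro-$\ell$ elements of $H^1\cap K_\ell$. By Goursat's lemma, the composition factors of $B_\ell/(H^1\cap K_\ell)$ occur among those of the $B_{\ell'}$ with $\ell'\in\mathcal P\setminus\{\ell\}$, multiplicities included. If $\ell>\ell_0$ they are therefore small, so $H_\ell^+$ contains every pro-$\ell$ element of $B_\ell$, and $[B_\ell:H_\ell^+]\le M^M$. If $\ell\le\ell_0$, then $B_\ell$ is pro-$\ell$ and $[B_\ell:H^+_\ell]\le M^{M|\mathcal P|}$. Hence $[H^1:H^+]\preccurlyeq1$. The components of $\chi_\ell(x)$ are products of eigenvalues of $x$, and (ii) follows.

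Fix $\ell\in\mathcal P$ and write $e=e_\ell$. Let $\Lambda_\ell$ be the span of the logarithms of the pro-$\ell$ elements $h\in H_\ell^+$. It is stable under $H^+_\ell$. We have $(h-1)^M\equiv0\bmod\ell$, and $h\equiv1\bmod \ell^{m_\ell}$ if $\ell$ is deep. In both the shallow and the deep case, the series $h^t=\sum\binom tj(h-1)^j$ is congruent modulo $\ell^{e+1}$ to an integral polynomial $h[t]$ of bounded degree. The same expansion of $\operatorname{Ad}h^t$ shows that it preserves $\Lambda_\ell\otimes\mathfrak o$ for $t\in\mathfrak o$.

The group $H^+_\ell$ is a product of a bounded number of groups $h_i^{\mathbb Z_\ell}$. For its image modulo $\ell$, this is a theorem of Hrushovski and Pillay [HP, §4]. For the kernel, the graded pieces of the congruence filtration form an increasing sequence of subspaces of $\mathrm{Mat}_M(\mathbb F_\ell)$, and we lift an adapted basis. Then $\Phi(t,Y)=\prod h_i[t_i]+\ell^eY$, where $Y$ is a matrix variable, satisfies (iv).

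Finally, take instead elements $h_i$ whose logarithms form a basis of $\Lambda_\ell$, and restrict $Y$ to a complement of $\mathfrak g_\ell$. We obtain a polynomial map of bounded degree from $\mathbb Z_\ell^{M^2}$ to $H^+_\ell+\ell^e\mathrm{Mat}_M(\mathbb Z_\ell)$. Its Jacobian at $0$ has valuation $d(\ell)+e(M^2-\dim\mathbf G)$. The integral of the absolute value of a polynomial of bounded degree is $\gg$ its absolute value at $0$, and the fibres of our map have boundedly many isolated points. So $H_\ell^+$ has $\gg\ell^{e\dim\mathbf G-d(\ell)}$ elements modulo $\ell^e$. This proves (iii).

## 3. From tangent lattices to volumes and point counts

### 3.1 Charts

A subset of $\overline{\mathbb Q}_\ell^{\,m}$ is called *definable* if it is given by a formula of bounded length in the language of valued fields, with arbitrary parameters. Recall that algebraically closed valued fields have quantifier elimination. A *chart* is a pair $(Y,Z)$, where $Y\subset\mathbb A^m$ is a smooth definable variety and $Z\subset Y\cap\mathfrak o^m$ is a definable subset. Its *tangent lattice* at $y\in Z$ is $T_y=T_yY\cap\mathfrak o^m$.

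**Lemma.** *Let $Z\subset\mathfrak o^m$ be definable, and let $\pi$ be a linear map sending $Z$ into a smooth definable variety $\mathcal X$. There are a dense open $\mathcal X'\subset\mathcal X$ and a chart $(Y,Z\cap Y)$ such that $Y$ lies in the Zariski closure of $Z$, $Y$ is étale over $\mathcal X'$, and $\pi(Z\cap Y)=\pi(Z)\cap\mathcal X'$. They are defined over the field generated by the parameters.*

By model completeness, a non-empty fibre of $Z$ over $x$ contains a point algebraic over $x$, the parameters and $\ell$. By logical compactness, such a point is found among the roots of finitely many polynomials, chosen independently of $\ell$ and of the parameters. Take the Zariski closure of the set of these points of $Z$. It is generically finite over $\mathcal X$, hence generically étale.

### 3.2 Volumes

**Lemma.** *Let $E/\mathbb Q_\ell$ have degree $e$, and let $O$ be a smooth definable variety over $E$ with a volume form $\Omega$. Let $(Y,Z)$ be a chart and $Y\to O$ a definable étale map, defined over an extension of $E$ of bounded degree. Suppose that $|\Omega|\le\lambda$ on a basis of $T_y$, for every $y\in Z$. Then the image of $Z$ meets $O(E)$ in a set of measure at most $(C\lambda)^e$.*

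A point of $Y$ above $O(E)$ is defined over an extension $E'/E$ of bounded degree. By Krasner's count there are at most $C^e$ such extensions, and we fix one. The hypothesis says that $|\Omega|\le\lambda\max|dy_{i_1}\wedge\dots\wedge dy_{i_r}|$, where $r=\dim O$. Expand the $y_i$ in an integral basis of $E'/E$. The same inequality then holds with the resulting $\mathfrak o_E$-valued functions. Any $r$ of these functions define a map to $\mathfrak o_E^r$ whose fibres have boundedly many isolated points, by Bézout's theorem. The change of variables formula concludes.

### 3.3 Images

**Lemma.** *Let $(Y,Z)$ be a chart and $c$ a linear form with $|c|\le\lambda$ on $T_y$ for all $y\in Z$. Then $c(Z)$ is covered by a bounded number of discs of radius $C\lambda$.*

The set $c(Z)$ is a union of boundedly many points and discs with finitely many smaller discs removed ([Ho]). Such a set of outer radius $R$ contains discs of every radius less than $R$. So it suffices to bound the radius $R$ of a disc contained in $c(Z)$. Apply 3.1 to $c$. Then apply 3.2 to the affine line and the form $dc$, over a field $E$ over which the chart and the disc are defined. This gives $R^e\le(C\lambda)^e$.

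### 3.4 Counting points of a number field

Let $E$ be a fixed number field of degree $f$. A *normed line* is a one-dimensional $E$-space $\mathcal L$ with a norm at each place, such that the product of the norms of any non-zero vector is $1$. An example is $\theta E\subset\overline{\mathbb Q}$, where some power of $\theta$ lies in $E^\times$. For each embedding $\sigma:E\to\overline{\mathbb Q}_\ell$, let $c\mapsto c_\sigma$ be a $\sigma$-linear isometry of $\mathcal L$ into $\overline{\mathbb Q}_\ell$. A *box of volume $B$* is the set of $c\in\mathcal L$ of norm $\le1$ at the places outside $S$ and of norm $\le B_v$ at the places $v$ above $S$, where $B=\prod B_v$.

For each $\ell\in\mathcal P$, suppose given a chart $(Y_\ell,Z_\ell)$, an integral linear map $\pi_\ell$ from its ambient space to $\overline{\mathbb Q}_\ell^{\,f}$, a vector $\tau_\ell$, and a lattice $\mathfrak a_\ell=\bigoplus_\sigma\ell^{a_\sigma}\mathfrak o$ with $0\le a_\sigma=O(e_\ell)$. Put $N\mathfrak a=\prod_\ell\ell^{\sum a_\sigma}$.

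**Lemma.** *Suppose that $\operatorname{cov}(\pi_\ell(T_y)+\mathfrak a_\ell)\ge w_\ell$ for all $y\in Z_\ell$. Let $\Sigma$ be the set of $c$ in a box of volume $B$ such that $(c_\sigma)+\tau_\ell\in\pi_\ell(Z_\ell)$ for all $\ell\in\mathcal P$. Then*
$$|\Sigma|\preccurlyeq\max(B,N\mathfrak a)\prod_\ell\ell^{-w_\ell}.$$

Enlarge the box so that $B\ge N\mathfrak a$. Replace $Z_\ell$ by $Z_\ell\times\mathfrak o^f$ and $\pi_\ell$ by $\pi_\ell+(\ell^{a_\sigma}t_\sigma)$. Then $\pi_\ell(T_y)\supset\mathfrak a_\ell$. For $E=\mathbb Q$ the lemma now follows from 3.3. In general the lattices $\pi_\ell(T_y)$ are not diagonal, and we remedy this by counting $\Sigma^q$, where $q=\lceil1/\varepsilon\rceil$.

Take $(c_1,\dots,c_q)\in\Sigma^q$ and lift each $c_i$ to a point $y_i\in Z_\ell$. Put $L=\bigoplus_i\pi_\ell(T_{y_i})$. For a family of $q\times q$ matrices $g_\sigma$, consider the linear forms $u_{j\sigma}=\sum_ig_{\sigma,ji}c_{i\sigma}$. Let $a_{j\sigma}$ be the least valuation of $u_{j\sigma}$ on the part of $L$ killed by all the $u_{j'\sigma'}$ with $j'<j$. We claim that, for generic integral $g_\sigma$,
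$$\sum_{j,\sigma}\min(a_{j\sigma},a_\sigma)\ge qw_\ell-\sum_\sigma a_\sigma.\tag{1}$$

Order the pairs $(j,\sigma)$ lexicographically. Let $a'_{j\sigma}$ be the least valuation of $u_{j\sigma}$ on the part of $L$ killed by all earlier forms. The $g_\sigma$ are unimodular, so $\sum a'_{j\sigma}=\operatorname{cov}L\ge qw_\ell$ and $a'_{j\sigma}\le a_\sigma$. By genericity, we may exchange rows $j$ and $j+1$ of the single matrix $g_\sigma$ without changing $a'_{j\sigma}$. This shows that $a'_{j\sigma}\le a_{j+1,\sigma}$ for $j<q$, and (1) follows.

The $a_{j\sigma}$ are differences of valuations of systems of minors. So (1) holds for the conjugates of a matrix $g\in\mathrm{Mat}_q(\mathfrak o_E)$ as soon as one polynomial of bounded degree and of Gauss norm $1$ takes a unit value at $g$. We can achieve this for all $\ell\in\mathcal P$ with an invertible $g$ of height $e^{O(|\mathcal P|)}$. Indeed, use the Chinese remainder theorem for the primes $\ell\le C|\mathcal P|$. Each other prime excludes a proportion less than $1/|\mathcal P|$ of a grid of side $C|\mathcal P|$.

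There are $\preccurlyeq1$ possibilities for $g$ and for the numbers $\min(a_{j\sigma},a_\sigma)$ rounded down to multiples of $1/q$. Fix them, and write $a''_{j\sigma}$ for the rounded values. The tuple is determined by the elements $u_j=\sum g_{ji}c_i$ of $\mathcal L$. Given $u_1,\dots,u_{j-1}$, apply 3.3 to each form $u_{j\sigma}$, on the part of the corresponding fibre of $Z_\ell^q$ where $a_{j\sigma}\ge a''_{j\sigma}$. It confines $u_j$ to $\preccurlyeq1$ translates of an adelic box of volume $\preccurlyeq B\prod_\ell\ell^{-\sum_\sigma a''_{j\sigma}}$. This quantity is at least $1$, so it also bounds the number of values of $u_j$. By (1),
$$|\Sigma|^q\preccurlyeq B^q\,N\mathfrak a\prod_\ell\ell^{f-qw_\ell}.$$
Take $q$-th roots.

## 4. Reduction to a sum over characteristic polynomials

### 4.1 Orbital integrals outside $\mathcal P$

**Lemma.** *Let $O$ be a class as in 1.3, defined over $\mathbb Q$. The following bounds are uniform in $O$.*

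*(i) For $\ell>\ell_0$, the volume of $O(\mathbb Q_\ell)\cap K_\ell$ is bounded.*

*(ii) For $v\in S$, the volume of $\{x\in O(\mathbb Q_v):\|x\|\le X\}$ is $\ll X^{1+\varepsilon}$.*

The appendices of Kottwitz and of Cluckers, Gordon and Halupczok to [ST] give (i) with a power of $\ell$ in place of a constant. That would not suffice here.

Write $x=k\,uz\,k^{-1}$, with $k$ in a Weyl translate of $\bar U(\mathfrak o)$. In case (i), the coordinates of $k$ and $u$ form a chart on which $\Omega$ is a unit, and 3.2 applies.

Consider (ii) for a finite $v$. Let $w$ be the Weyl element whose Schubert cell is a free orbit of $U$, and let $\xi\in V_\rho$ be a primitive vector of weight $w\rho$. On the Bott–Samelson compactification of this cell, the logarithmic canonical bundle is the inverse of the bundle attached to $\rho$ ([BK, 2.2.2]). So in each of its standard integral charts
$$|du|=\|u\xi\|\prod|dt_j/t_j|\prod|dt_j|.$$
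The first product is over the boundary coordinates, and these satisfy $|t_j|\ge\|u\xi\|^{-1}$. Moreover $\|x\|\ge\|uz\xi\|=|\delta_P(z)|^{-1/2}\|u\xi\|$, and $|\delta_P(z)|^{1/2}\le X$. The boundary coordinates thus have valuation $O(\log 2X)$. Fix the integral parts of these valuations and rescale the coordinates. On each of the resulting charts, 3.2 applies with $\lambda\ll X$.

For $v=\infty$, majorize the indicator function by smoothing it on both sides. Since $\Xi(g)\gg\|g\|^{-1}$, each Schwartz seminorm of the majorant is $\ll X^{1+\varepsilon}$. By [HC, §17], the invariant integral and its derivatives are bounded on the regular set by such seminorms. The normalized orbital integral at a singular element is a constant multiple of the limit of one of these derivatives, and only finitely many constants occur.

### 4.2 The trace formula

Suppose $2\le X\ll V$. Call a geometric class *relevant* if it contains an element of $\mathbf G(\mathbb Q)$ conjugate under $\mathbf G(\mathbb A)$ into $B(X)\times H'$. Such elements are semisimple and neat, so their centralizers are geometrically Levi subgroups. Put $\mathbb Q_{\mathcal P}=\prod_{\mathcal P}\mathbb Q_\ell$.

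**Lemma.** *We have*
$$\mathcal N(H',X)\preccurlyeq X\sum_{O\ \mathrm{relevant}}\operatorname{vol}\big(O(\mathbb Q_{\mathcal P})\cap H'\big).$$

Let $f$ be the indicator function of $B(X)\times H'$. By strong approximation, the left side is a constant times $\int_{\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)}\sum_\gamma f(x^{-1}\gamma x)\,dx$. Unfold this integral, using Tamagawa measures on the centralizers. An adelic class contains at most $|\ker^1(\mathbb Q,\mathbf G_\gamma)|$ rational classes. The product of this number with the Tamagawa number of $\mathbf G_\gamma$ is $|\operatorname{Pic}\mathbf G_\gamma|$ ([Sa], [K2]), which is bounded.

Let $\chi$ be the Galois representation on the characters of $\mathbf G_\gamma$. It depends only on $O$, and it has no invariants since $\mathbf G$ is anisotropic. The contribution of $O$ is thus $\ll\int_{O(\mathbb A)}f$, for the measure $L(1,\chi)\prod_vL_v(1,\chi)^{-1}|\Omega|_v$.

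The eigenvalues of $\gamma$ are $S$-units of height $O(\log X)$. So $\chi$ factors through a field of bounded degree and of discriminant $\ll V^{O(1)}$. Artin induction and the Brauer–Siegel theorem give $L(1,\chi)\preccurlyeq1$.

Let $\ell\notin S\cup\mathcal P$. If $\ell$ does not divide $D(\gamma)$, then $O(\mathbb Q_\ell)\cap K_\ell$ is a single $K_\ell$-orbit, with reductive stabilizer over $\mathbb Z_\ell$ ([K1, 7.1]). Counting points modulo $\ell$ gives the volume $L_\ell(1,\chi)(1+O(\ell^{-2}))$. The product of the primes dividing $D(\gamma)$ is $\ll V^{O(1)}$, and each of them contributes a constant, by 4.1(i). The places of $S$ contribute $X^{1+\varepsilon}$, by 4.1(ii) and a dyadic decomposition.

### 4.3 Families of classes in case (A)

Let $E=F$ if $G$ is inner, and let $E$ be the associated quadratic extension otherwise. Write the characteristic polynomial of a relevant class as $P=\prod_mP_m^m$, where $P_m\in E[T]$ has for roots the eigenvalues of multiplicity $m$. Let $k_m=\deg P_m$, $k=k_1$ and $t=n-k$. If some repeated eigenvalue has multiplicity $m>t/2$, put $t'=t-m$. Otherwise put $t'=t$.

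The constant terms of the $P_m$ are $S$-units of $E$ of height $O(\log X)$. We fix them and the $k_m$. We also fix, up to $O(1)$, the logarithms of the absolute values of the roots of each $P_m$ at the places above $S$. There are $\preccurlyeq1$ such choices. For a polynomial $Q$ with roots $z_a$, put
$$\rho(Q)=\tfrac12\sum_{v\in S}\ \sum_{\iota:F\to\overline{\mathbb Q}_v}\ \sum_{a<a'}\big|\log|\iota(z_a/z_{a'})|_v\big|.$$
Comparing spectral radius and norm in $V_\rho$ gives $\rho(P)\le\log X$. Take one relevant class with the chosen data, and define $\kappa_1,\kappa_2$ by
$$\rho(P_1)=\kappa_1\log X,\qquad\sum_{m\ge2}\rho(P_m)=\kappa_2\log X.$$
With the convention that $t'/t=0$ when $t=0$, we have
$$\kappa_2\le\frac{t'}{4n},\qquad\kappa_1+\kappa_2\le\max\Big(\frac{k-1}{n-1},\frac{t'}{4t}\Big).\tag{1}$$

Indeed, $\rho(Q)/\deg Q$ is superadditive in $Q$. This is the inequality $2\mathbb E|x-y|\ge\mathbb E|x-x'|+\mathbb E|y-y'|$ for independent real variables, $x'$ and $y'$ being copies of $x$ and $y$. If $m\ge2$ and $k_m\ge2$, then $mk_m\le t'$, so $m/k_m\ge4/t'$. Hence
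$$\sum_{m\ge2}\rho(P_m)\le\frac{t'}{4t}\rho(P/P_1)\le\frac{t'}{4n}\rho(P).$$
For $k\ge2$, the triangle inequality gives $\rho(P)\ge\frac{n-1}{k-1}\rho(P_1)+\rho(P/P_1)$. This proves (1).

Divide the roots of $P_1$ by a $k$-th root of their product, and take as *coordinates* their elementary symmetric functions $c_1,\dots,c_{k-1}$. We group the coordinates into *blocks*, each of which is a normed line. In the inner case each coordinate is a block. In the outer case, $c_i$ and $c_{k-i}$ are conjugate and form one block over $E$, and the middle coordinate, if any, is a block over $F$.

Let $\varpi_i$ be the $i$-th fundamental weight. Summing over $v$ and $\iota$ its value on the ordered logarithms of the roots gives a concave sequence $b_i$, with $b_0=b_k=0$ and $\sum b_i=\rho(P_1)$. In the outer case we replace $b$ by its symmetrization. The block of $c_i$ then lies in a box of volume $\asymp e^{rb_i}$, where $r\in\{1,2\}$ is the size of the block.

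The same description applies to the other $P_m$, so there are $\ll X^{\kappa_2}$ possibilities for them. Once they are fixed, we call *family* the variety $\mathcal X\subset\mathbf G$ of semisimple elements obtained by letting $P_1$ vary, with its constant term fixed and its roots remaining simple eigenvalues. Its root system is by definition $\Psi=A_{k-1}$.

Order the blocks by increasing $b$, so that each initial segment has the form $\{1,\dots,a\}\cup\{k-a',\dots,k-1\}$. To a block which completes such a segment, of length $i=a+a'$, attach the weight $\beta=\frac{i+1}{k(k-1)}$. If $b_*$ is the value of $b$ on this block, then
$$\beta\sum b_j\le b_*.\tag{2}$$
This is clear for $i=k-1$. Otherwise, for $a<j<k-a'$, concavity gives $b_j-b_*\le b_*\min\big(\frac{j-a}a,\frac{k-a'-j}{a'}\big)$. For $i=1$ this yields $\sum b_j\le b_*k(k-1)/2$. For $2\le i\le k-2$ it yields
$$\sum b_j\le b_*\Big(k-1+\frac{(k-i)^2}{2i}\Big)\le b_*\frac{k(k-1)}{i+1}.$$

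### 4.4 Families of classes in case (H)

Consider the eigenvalues of a relevant class in the representation of dimension $N$. All conjugates of a repeated eigenvalue lie on the unit circle. By Kronecker's theorem and neatness, it equals $1$. So the eigenvalues other than $1$ are $k$ simple pairs $z_j^{\pm1}$. For given $k$, let the family $\mathcal X$ be the variety of semisimple elements of this shape. Put
$$\Psi=B_k,\ h=2k-1\quad\text{if }2k<N;\qquad\Psi=D_k,\ h=2k-2\quad\text{if }2k=N.$$
In the second case $k\ge4$. The family with $k=0$ contributes $O(1)$ to the sum in 4.2, and we leave it aside.

Put $\xi_j=z_j^{1/2}+z_j^{-1/2}$, $\eta_j=z_j^{1/2}-z_j^{-1/2}$ and $x_j=z_j+z_j^{-1}$. The first coordinates are the *spin coordinates*: $\prod\xi_j$ and, for $D_k$, also $\prod\eta_j$. They are given by the spin or half-spin characters. The remaining coordinates are the first $k-1$ (for $B_k$) or $k-2$ (for $D_k$) elementary symmetric functions of the $x_j$.

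Each coordinate is a block over $F$. The large eigenvalue is at most $X^{2/(N-2)}$. So a spin coordinate lies in a box of volume $\asymp X^{1/(N-2)}$, and we give it the weight $\beta=1/h$. Any other coordinate lies in a box of volume $\asymp X^{2/(N-2)}$, and we give it the weight $2/h$. Put $\kappa_1=h/(N-2)$ and $\kappa_2=0$.

In both cases (A) and (H), the coordinates define a smooth map $c$ on $\mathcal X$ whose fibres are the classes $O_c$. Let the $i$-th block have size $r_i$, weight $\beta_i$ and a box of volume $B_i$. For every $Q\ge1$,
$$\prod_i\max(B_i,Q^{r_i\beta_i})\ll\max(X^{\kappa_1},Q).\tag{1}$$
In case (A) this follows from 4.3(2).

## 5. The local inequalities

In this section we fix a family $\mathcal X$, a prime $\ell\in\mathcal P$ and a point $x\in\mathcal X\cap\mathbf G(\mathfrak o)$. We write $\Lambda=\Lambda_\ell\otimes\mathfrak o$ and $d=d(\ell)$. Each factor of $\mathbf G$ carries a copy of $\Psi$. Sums over $\Psi$ are over positive roots, in all the factors unless we say otherwise.

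### 5.1 Definition of the numbers $\nu_\alpha$ and $\mu_\alpha$

Order the distinct eigenvalues of $x$ in each factor. In case (A) put the simple ones first. In case (H) use the order $z_1,\dots,z_k,1,z_k^{-1},\dots,z_1^{-1}$. This determines a parabolic $P=LU$. After conjugation by $\mathbf G(\mathfrak o)$, it is standard and $x\in Uz$, with $z$ central in $L$.

Let $\mathfrak z$ be the span of the coroots of $\Psi$. A tangent vector $\delta x$ to $\mathcal X$ moves $P$ by some $\delta P\in\mathfrak g/\mathfrak p$. Identifying $\delta x$ with $x^{-1}\delta x\in\mathfrak g$, we have
$$0\to\mathfrak z\oplus\mathfrak u\to T_x\mathcal X\to\mathfrak g/\mathfrak p\to0,\qquad x^{-1}\delta x\equiv(\operatorname{Ad}x^{-1}-1)\,\delta P\pmod{\mathfrak p}.\tag{1}$$

Let $Z$ be the connected centre of $L$ in case (A), and the torus with Lie algebra $\mathfrak z$ in case (H). A generic dominant cocharacter of $Z$ defines a $P$-stable filtration of $\mathfrak g$. Let $\mathcal T$ be the lattice of integral $\delta\in\mathfrak g/\mathfrak p$ such that
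$$(\operatorname{Ad}x^{-1}-1)\delta\in\Lambda+\mathfrak p,\qquad[\delta,\Lambda\cap\mathfrak f]\subset\Lambda+\mathfrak f\quad\text{for each step }\mathfrak f\text{ of the filtration}.$$
It contains $\ell^{e_\ell}$ times the standard lattice. The second condition says that $\delta$ is an integral tangent vector at $\mathfrak f$ to the Grassmannian of $\Lambda$. Taking leading terms, it gives
$$[\operatorname{gr}\mathcal T,\operatorname{gr}\Lambda]\subset\operatorname{gr}\Lambda.\tag{2}$$
Put $\Lambda_0=\operatorname{gr}\Lambda\cap\mathfrak z$, $d_0=\operatorname{cov}\Lambda_0$ and $\bar d=d-d_0$.

Take leading terms a second time, for a generic cocharacter of the maximal torus. The inclusion (2) persists. The lattice $\Lambda$ now gives an exponent $n_\alpha\ge0$ in each root space $\mathfrak g_\alpha$. For each root $\alpha$ of $U$, the lattice $\mathcal T$ gives an exponent $\tau_\alpha\ge0$ in $\mathfrak g_{-\alpha}$. Put
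$$d_\alpha=n_\alpha+n_{-\alpha},\qquad\nu_\alpha=n_\alpha+\tau_\alpha,\qquad\nu=\sum_{\alpha\in U}\nu_\alpha.$$

For $\alpha\in\Psi$, let $\bar\nu_\alpha$ be the sum of the $\nu_\gamma$ over the roots $\gamma$ of $U$ that agree with $\alpha$ on $Z$. This is just $\nu_\alpha$, except for the short roots of $B_k$. Then
$$\Lambda^{\min}:=\sum_{\alpha\in\Psi}\ell^{\bar\nu_\alpha}\mathfrak o\,\alpha^\vee\subset\Lambda_0.$$
Indeed, a sublattice of colength $a$ contains $\ell^a$ times the standard lattice. So (2) gives $\ell^{\bar\nu_\alpha}\gamma^\vee\in\operatorname{gr}\Lambda$ for each such $\gamma$, and the sum of these $\gamma^\vee$ is a non-zero multiple of $\alpha^\vee$.

For a character $\chi$ of the maximal torus, put
$$\mu_\chi=\min\Big(\operatorname{val}(\chi(z)-1),\ \min\{\bar\nu_\alpha:\alpha\in\Psi,\ \langle\chi,\alpha^\vee\rangle\ne0\}\Big).$$
We have $\mu_{\chi\pm\chi'}\ge\min(\mu_\chi,\mu_{\chi'})$. Finally put
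$$\mathcal C=\sum_{\alpha\in\Psi}(\bar\nu_\alpha+\mu_\alpha),\qquad W=\nu+\sum_{\alpha\in\Psi}\mu_\alpha.$$

Let $\alpha,\gamma$ be roots of $U$. By (2), the twice graded lattice contains $\ell^{\nu_\alpha}\alpha^\vee$, and
$$d_\alpha\le\nu_\alpha+\mu_\alpha,\qquad d_\alpha\le2\nu_\alpha,\qquad d_{\alpha-\gamma}\le\nu_\alpha+\nu_\gamma\ \text{ if }\alpha-\gamma\text{ is a root}.\tag{3}$$
For the first inequality, use the first condition defining $\mathcal T$ and bracket with $\Lambda^{\min}$. For the second, bracket with $\ell^{\nu_\alpha}\alpha^\vee$. For the third, add $n_{\alpha-\gamma}\le n_\alpha+\tau_\gamma$ and $n_{\gamma-\alpha}\le n_\gamma+\tau_\alpha$.

### 5.2 Comparison with the index

**Proposition.** *We have $(\kappa_1+\kappa_2)\bar d\le W$ and $\kappa_2\bar d+\mathcal C\le W$.*

The number $\bar d$ is at most $\sum_{\alpha\in U}d_\alpha$ plus the covolume of the image in $\mathfrak l/\mathfrak z$ of the twice graded lattice. The bounds below are additive over the factors, so we argue in one factor.

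*Case (A).* Let $J$ be the set of indices of the simple eigenvalues, and $R$ the set of the $t$ other indices. Write $\nu_{JR}$ and $\nu_{RR}$ for the sums of the $\nu_\alpha$ over the roots of $U$ joining $J$ to $R$, and $R$ to $R$. Then $W=\mathcal C+\nu_{JR}+\nu_{RR}$. Moreover $\bar d$ is at most the sum of all the $d_\alpha$, $\alpha>0$, plus a toral term. The latter is at most the sum of the $\nu_\alpha$ over any set of roots of $U$ forming a spanning tree once $J$ is contracted to a point.

Suppose first that $k\ge2$. For $j\ne j'$ in $J$ and $a\in R$, the larger of $\mu_{ja},\mu_{j'a}$ is at most $\nu_{jj'}$, and the smaller is at most $\mu_{jj'}$. Summing over pairs gives $(k-1)\sum_j\mu_{ja}\le\mathcal C$. Apply the first inequality of 5.1(3) to the roots meeting $J$. For $a,a'\in R$ use $d_{aa'}\le\nu_{ja}+\nu_{ja'}$, take for tree the star joining $j$ to $R$, and average over $j\in J$. We obtain
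$$\bar d\le\Big(1+\frac t{k-1}\Big)\mathcal C+\Big(1+\frac tk\Big)\nu_{JR}\le\frac{n-1}{k-1}W.\tag{1}$$

Suppose next that $t'>0$, so that $t\ge4$. We show that
$$\bar d\le\Big(2+\frac kt\Big)\nu_{JR}+\frac{4t}{t'}\nu_{RR}.\tag{2}$$
The roots joining $J$ to $R$ contribute at most $2\nu_{JR}$. For the roots inside $J$, average $d_{jj'}\le\nu_{ja}+\nu_{j'a}$ over $a\in R$. Together with one edge of the tree from $J$ to $R$, they contribute at most $\frac kt\nu_{JR}$.

Inside $R$, the roots of $U$ are the edges of a complete multipartite graph. Let $m_a$ be the size of the part containing $a$. For an edge, use $d_\alpha\le2\nu_\alpha$. For $a,a'$ in the same part, average $d_{aa'}\le\nu_{ab}+\nu_{a'b}$ over the $b\in R$ outside that part. For the rest of the tree, average over all spanning trees of the graph. By Kirchhoff's theorem, the edge $ab$ occurs with probability equal to its effective resistance, which is $(1-\frac1t)\big(\frac1{t-m_a}+\frac1{t-m_b}\big)$. The total coefficient of $\nu_{ab}$ is therefore at most
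$$2+\frac{m_a}{t-m_a}+\frac{m_b}{t-m_b}\le\frac{4t}{t'}.$$
This proves (2).

We now use 4.3(1). Since $\kappa_2\le t'/4n$, inequality (2) gives $\kappa_2\bar d\le\nu_{JR}+\nu_{RR}$, which is the second assertion. If the maximum in 4.3(1) is $\frac{k-1}{n-1}$, the first assertion follows from (1). Otherwise, unless the maximum is $0$, we have $\frac{k-1}{n-1}<\frac14$, hence $k\le t$, and the first assertion follows from (2).

*Case (H).* Here $W=\mathcal C$ and $\kappa_2=0$. If $\Psi=D_k$, then $\mathfrak l=\mathfrak z$, and 5.1(3) gives $\bar d\le W$.

Suppose $\Psi=B_k$ and put $m=N-2k$. Write $\bar\nu_j,\mu_j$ for the numbers attached to the short root $\epsilon_j$. Let $a,a'$ be distinct weights of the $m$-dimensional space fixed by $z$. The bracket of root vectors for $\epsilon_j+a$ and $-\epsilon_j+a'$ is, modulo $\mathfrak z$, the basis vector $a\wedge a'$ of $\mathfrak l/\mathfrak z=\mathfrak{so}_m$. Exchanging $a$ and $a'$ gives the same vector. Averaging the two resulting bounds, the covolume in $\mathfrak{so}_m$ is at most $\frac{m-1}2\bar\nu_j$, for each $j$. With 5.1(3) this gives
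$$\bar d\le W+(m-1)\Big(\sum_j\mu_j+\frac1{2k}\sum_j\bar\nu_j\Big).$$
For $\alpha=\epsilon_j\pm\epsilon_{j'}$ we have $\nu_\alpha+\mu_\alpha\ge\mu_j+\mu_{j'}$, as in case (A). So $W\ge(2k-1)\sum\mu_j+\sum\bar\nu_j$. Hence
$$\bar d\le\Big(1+\frac{m-1}{2k-1}\Big)W=W/\kappa_1.$$

### 5.3 The differential of the characteristic polynomial

Let $\mathcal C_\iota$ be the part of $\mathcal C$ coming from the factor $\iota$. In the $i$-th block, let $\mathfrak a_i$ be the diagonal lattice with exponent $\beta_i\mathcal C_\iota$ at each coordinate of the factor $\iota$. For a lattice $\Lambda_1\subset\mathfrak z$, let $L_i(\Lambda_1)$ be the projection to the $i$-th block of the vectors of $dc_z(\Lambda_1)$ whose earlier blocks vanish.

**Proposition.** *If $\Lambda_1\supset\Lambda^{\min}$, then*
$$\sum_i\operatorname{cov}\big(L_i(\Lambda_1)+\mathfrak a_i\big)\ge\operatorname{cov}\Lambda_1+\sum_{\alpha\in\Psi}\mu_\alpha.$$

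We work on the torus of the simply connected group of type $\Psi$. The Jacobian of $c$ is the Weyl denominator $\Delta$. In each factor we shall construct a rational vector field $\varphi$ for each coordinate, with three properties.

(a) $\varphi$ moves its own coordinate at a speed which is a unit. It fixes the other coordinates of its block and those of all earlier blocks.

(b) Its poles are simple and lie on the hypersurfaces $\alpha=1$, with residue parallel to $\alpha^\vee$.

(c) At an integral point $z'$ with $\operatorname{val}(\alpha(z')-1)=\mu_\alpha$ for all $\alpha\in\Psi$, the vector $\tilde\varphi=\ell^{\beta\mathcal C_\iota}\varphi$ lies in $\Lambda^{\min}$. Here $\beta$ is the weight of the block.

Let us first see that this suffices. Choose a basis $\ell^{s_j}\lambda_j$ of $\Lambda^{\min}$ among its generators, and put $z'=z\prod\lambda_j(1+\ell^{s_j}t_j)$, with generic $t_j\in\mathfrak o$. Then $z'$ is as in (c). Also $|f(z)|\le|f(z')|$ for any given finite set of regular functions $f$, since the constant term of a polynomial is bounded by its Gauss norm.

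By (b), the product of $\Delta$ with any exterior product of the $\tilde\varphi$ is regular. By (c), its coordinates in a basis of the exterior algebra of $\Lambda^{\min}$ have valuation at least $\sum\mu_\alpha$ at $z'$, hence at $z$. It follows that adjoining all the $\tilde\varphi(z)$ to $\Lambda^{\min}$ lowers its covolume by at most $\operatorname{val}\Delta(z)-\sum\mu_\alpha$. The same holds for the larger lattice $\Lambda_1$. Call $\Lambda_1'$ the result of adjoining them to $\Lambda_1$. By (a), $L_i(\Lambda_1')\supset L_i(\Lambda_1)+\mathfrak a_i$. Since $\sum_i\operatorname{cov}L_i(\Lambda_1')=\operatorname{cov}\Lambda_1'+\operatorname{val}\Delta(z)$, the proposition follows.

From now on we work in one factor and drop $\iota$. For $s\ge0$, let $\mathfrak z_s$ be the span of the coroots with $\bar\nu_\alpha\le s$. Define the *count at level $s$* as
$$\#\{\alpha>0:\bar\nu_\alpha>s\}+\#\{\alpha>0:\mu_\alpha>s\}.$$
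Its integral over $s$ is $\mathcal C$. By definition of $\mu$, if $\mu_\alpha>s$ then every root $\gamma$ not orthogonal to $\alpha$ has $\bar\nu_\gamma>s$.

#### 5.3.1 Case (A)

Consider a block completing an initial segment of length $i$. By averaging, there is a set $I$ of $i+1$ indices whose roots contribute at most $i\beta\mathcal C$ to $\mathcal C$. Vary only the factor $Q=\prod_{j\in I}(T-z_j)$, keeping its constant term. Its $i$ free coefficients are related to the first $i$ coordinates by a triangular substitution with units on the diagonal. So a variation $\delta Q$ with integral coefficients achieves (a). The $j$-th component of the resulting field is
$$-\delta Q(z_j)\big/z_jQ'(z_j),$$
and (b) is clear.

Let $s_0$ be the least $s$ for which $\mathfrak z_s$ contains the coroots of $I$. For (c), it suffices to show that, for each $j\in I$,
$$s_0+\sum_{j'\in I\setminus\{j\}}\mu_{jj'}\le\beta\mathcal C.$$
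The left side is $\int_0^{s_0}q(s)\,ds$, where $q(s)=1+\#\{j':\mu_{jj'}>s\}$. We check that, for $s<s_0$, the roots of $I$ contribute at least $iq(s)$ to the count.

If $q=1$, the coroots lying in $\mathfrak z_s$ divide $I$ into at least two classes, so at least $i$ roots have $\bar\nu>s$. If $q\ge2$, there are $q$ indices with pairwise $\mu>s$, and every root involving one of them has $\bar\nu>s$. The contribution is then at least $q(i+1-q)+q(q-1)=iq$. Integrating gives (c).

#### 5.3.2 Case (H)

For $k=1$, take $\varphi=\eta_1^{-1}z_1\partial/\partial z_1$. Suppose $k\ge2$. At level $s$, join two indices if $\mu_{\epsilon_j\pm\epsilon_{j'}}>s$ for some sign, and call the connected components *clusters*. By the ultrametric inequality, a cluster of size $q\ge2$ is either *double*, with both signs occurring for every pair, or *single*, with exactly one sign for every pair. Put $q^*=q$ for a double cluster and $q^*=\lceil q/2\rceil$ for any other.

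Let $s_0$ be the least $s$ with $\mathfrak z_s=\mathfrak z$. For $s<s_0$ and every cluster,
$$\text{the count at level }s\text{ is at least }hq^*.\tag{1}$$
To see this, put $\theta=1$ for $B_k$ and $\theta=0$ for $D_k$, so that $h=2k-2+\theta$. There are four cases.

- If $q=1$: at least $h$ positive coroots lie outside any proper subspace.
- If the cluster is double: the count is at least $2q(k-q)+2q(q-1)+\theta q=hq$.
- If it is single and $q=2$: the count is at least $4(k-2)+2+2\theta\ge h$.
- If it is single and $q\ge3$: every root involving it has $\bar\nu>s$, so the count is at least $2q(k-q)+\frac32q(q-1)+\theta q\ge h(q+1)/2$.

The clusters are nested as $s$ increases, and a subcluster of a single cluster is single. In each maximal single cluster, invert some of the $z_j$ so that the sign which occurs is always minus. Order its indices so that all subclusters are intervals, and then invert every second $z_j$. This changes the coordinates at most by a sign. After this choice, for every $j$ and $s$,
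$$1+\#\{j':\mu_{\epsilon_j-\epsilon_{j'}}>s\}\le q^*,\tag{2}$$
where $q^*$ refers to the cluster of $j$.

Put $Q=\prod_j(T-z_j)$. The spin coordinates are $Q(-1)$ and $Q(1)$ divided by $\pm\prod z_j^{1/2}$. Take $\delta Q=T$ for $B_k$, and $\delta Q=T(T\mp1)$ for $D_k$. The formula of 5.3.1 gives fields satisfying (a) and (b). By (2) and (1),
$$s_0+\sum_{j'\neq j}\mu_{\epsilon_j-\epsilon_{j'}}\le\int_0^{s_0}q^*\,ds\le\mathcal C/h,$$
which is (c).

For the other coordinates, vary $R=\prod(T-x_j)$ by an integral polynomial vanishing at $-2$ (for $B_k$) or at $\pm2$ (for $D_k$). This fixes the spin coordinates, and (a) can be achieved. Since $z_j\,\partial x_j/\partial z_j=\xi_j\eta_j$, the $j$-th component of the field is
$$\frac{g(x_j)\,\xi_j}{\eta_jR'(x_j)}\quad(B_k),\qquad\frac{g(x_j)\,\xi_j\eta_j}{R'(x_j)}\quad(D_k),$$
with $g\in\mathbb Z[T]$. Property (b) is clear. The denominator has one factor for each positive root involving $j$. The number of these roots with $\mu>s$ is at most $2q^*-1$; here note that $\mu_{\epsilon_j}>s$ makes a cluster of size $\ge2$ double. So (c) follows from $\int_0^{s_0}2q^*\,ds\le2\mathcal C/h$. This ends the proof of the proposition.

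### 5.4 The tangent lattice of a coset

Let $T^\sharp$ be the lattice of vectors of $T_x\mathcal X\cap\Lambda$ with $\delta P\in\mathcal T$. Let $\Lambda_1\subset\mathfrak z$ be its image under $dz$; it contains $\Lambda_0$. Let $u$ be the covolume of $T^\sharp\cap\ker dc$ with respect to $\Omega$. Put
$$w_i=\operatorname{cov}(L_i(\Lambda_1)+\mathfrak a_i),\qquad w_i'=\operatorname{cov}(L_i(\mathfrak z(\mathfrak o))+\mathfrak a_i).$$
All these numbers lie between $0$ and $O(e_\ell)$.

**Corollary.** *We have $u\ge\nu$, $\ u+\sum w_i\ge W+d_0$ and $\nu+\sum w_i'\ge W$.*

The exact sequence 5.1(1) gives $u+\operatorname{cov}\Lambda_1\ge\nu+d_0$, and $\operatorname{cov}\Lambda_1\le d_0$. This is the first inequality. The two others follow from 5.3, applied to $\Lambda_1$ and to $\mathfrak z(\mathfrak o)$.

**Lemma.** *Let $hH_\ell^+$ be a coset contained in $\mathbf G(\mathfrak o)$. Outside a proper closed subvariety, $\mathcal X\cap hH^+_\ell$ is covered by boundedly many charts, étale over $\mathcal X$ and defined over an extension of bounded degree, whose tangent lattices are contained in the lattices $T^\sharp$. The coordinates $c$ are among the coordinates of these charts.*

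Consider the integral tuples consisting of:

- a point $x\in\mathcal X$ and its coordinates $c$;
- a vector $t$ with $x=h\Phi(t)$;
- the coordinates of $P$ in a standard affine chart of the flag variety;
- the coordinates of each step $\mathfrak f$ in a standard affine chart of the Grassmannian of $\Lambda$.

There are boundedly many choices of affine charts, and we apply 3.1 to each. On a tangent lattice, the differential of $t$ is integral, so $x^{-1}\delta x\in\Lambda$ by part (iv) of the lemma of section 2. By 5.1(1) and the integrality of the other differentials, $\delta P\in\mathcal T$.

## 6. Proof of the density theorem

### 6.1 The count

**Proposition.** *For $2\le X\ll V$ we have $\mathcal N(H',X)\preccurlyeq X$.*

By 4.2, 4.3 and 4.4, it suffices to prove, for each family $\mathcal X$, that
$$X^{\kappa_2}\sum_c\operatorname{vol}\big(O_c(\mathbb Q_{\mathcal P})\cap H'\big)\preccurlyeq1,\tag{1}$$
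where $c$ runs through the product of the boxes. Decompose $H'$ into its $A=[H':H^+]$ cosets. By section 2,
$$A\preccurlyeq V^{-1}\prod_\ell\ell^{d(\ell)}.\tag{2}$$

The volume of $O_c(\mathbb Q_\ell)\cap hH^+_\ell$ is locally constant in $c$, because $c$ is smooth on $\mathcal X$ and proper on $\mathcal X\cap hH_\ell^+$. At each $\ell$ we may therefore translate all the $c$ by one small generic vector $\tau_\ell$. The exceptional subvarieties in the lemma of 5.4 then meet each fibre in measure zero.

Define the *type* of a point at $\ell$ to be the list of the numbers $\mathcal C_\iota,W,\nu,d_0,u,w_i,w_i'$, each known up to $\varepsilon$. Over all of $\mathcal P$ there are $\preccurlyeq1$ types, and rounding costs a factor $\preccurlyeq1$. So we fix a type, and we bound in two ways its contribution $\Sigma$ to the sum in (1). Put
$$Q=\prod_\ell\ell^{\mathcal C},\qquad \mathcal M=\max(X^{\kappa_1},Q).$$

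First fix a coset. By 3.2, the points of the given type in one fibre have volume $\preccurlyeq\prod\ell^{-u}$. We count the possible $c$ block by block. Once the earlier blocks are fixed, apply 3.4 to the corresponding fibres of the charts, restricted to the definable set where its hypothesis holds with $w_i$. The $i$-th block then takes $\preccurlyeq\max(B_i,Q^{r_i\beta_i})\prod\ell^{-w_i}$ values. By 4.4(1) and the corollary of 5.4, summing over the cosets gives
$$\Sigma\preccurlyeq A\,\mathcal M\prod_\ell\ell^{-W-d_0}.$$

Next fix $c$ instead. By part (ii) of the lemma of section 2, the class $O_c$ meets $\preccurlyeq1$ cosets. So it contributes $\preccurlyeq\prod\ell^{-\nu}$. We count the possible $c$ in the same way, but now with the chart given by the integral points of the torus, and with the numbers $w'_i$. This gives
$$\Sigma\preccurlyeq\mathcal M\prod_\ell\ell^{-W}.$$

Let $0\le\kappa\le1$. Take the geometric mean of the two bounds with weights $\kappa$ and $1-\kappa$, and use (2):
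$$\Sigma\preccurlyeq V^{-\kappa}\mathcal M\prod_\ell\ell^{\kappa\bar d-W}.$$
If $\mathcal M=X^{\kappa_1}$, take $\kappa=\kappa_1+\kappa_2$. If $\mathcal M=Q$, take $\kappa=\kappa_2$. Since $X\ll V$, the two inequalities of 5.2 give (1) in these two cases respectively.

**Corollary.** *Let $f$ be a function supported in $B(CV^{1/2})$. Suppose $|f|\le f'$, where $f'$ is bi-invariant under a special maximal compact subgroup. Then the square of the Hilbert–Schmidt norm of $f$ on $L^2(\Gamma_H\backslash G_S)$ is $\preccurlyeq V\|f'\|_2^2$.*

This norm can only increase when $H$ is replaced by $H'$. Its square is then
$$\int_{\Gamma_{H'}\backslash G_S}\sum_{\gamma\in\Gamma_{H'}}(f*f^*)(x^{-1}\gamma x)\,dx.$$
We have $|f*f^*|\le\|f'\|_2^2\,\Xi$, by the bound for coefficients of the regular representation ([CHH]). Decompose dyadically according to $\|x^{-1}\gamma x\|$ and apply the proposition.

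### 6.2 A uniform lower bound for non-tempered representations

**Lemma.** *Let $\mathcal A$ be a bounded set. There is a function $f_0\ge0$ in $C_c^\infty(G_S)$ with the following property. For every $R$ there is a finite set of elements $a\in G_S$, with $\|a\|\ge R$, such that for each $\pi\in\mathcal A$ with $p(\pi)>2$, one of the operators $\pi(f_0)\pi(a)$ has spectral radius at least $\|a\|^{-2/p(\pi)-\varepsilon}$.*

We use Casselman's description of the growth of coefficients by the exponents of Jacquet modules ([Ca], [CM]). It gives a standard parabolic $P=MN$, minimal at the real place, and an embedding of $\pi$ in the unnormalized induction of an irreducible representation $\sigma$ of $M$, with the following property. Consider the cone of elements of the split centre of $M$ that contract $N$. On one of its extreme rays, the central character $\chi$ of $\sigma$ satisfies $|\chi(a)|\asymp\|a\|^{-2/p(\pi)}$. The embedding is continuous on smooth vectors, by the Casselman–Wallach theorem.

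As $\pi$ runs through $\mathcal A$, the real components of $\sigma$ stay in a compact set, and so does $|\chi|$. Also $\pi$ has vectors of the given types fixed by a compact open subgroup $K_0$ of the finite part of $G_S$. We take $K_0$ normal in the maximal compact subgroup and with Iwahori decompositions. We choose $a$ far from the walls, but so far along the extreme ray that $\frac34|\chi(a)|\ge\|a\|^{-2/p(\pi)-\varepsilon}$. Finitely many $a$ suffice.

Choose a neighbourhood $\omega$ of $1$, with finite part $K_0$, such that each $g\in\omega^2$ is a product $p\bar n$. Here $\bar n$ lies in a fixed compact set $\bar\omega\subset\bar N$, and $p\in P$ is such that $\sigma(p)$ is within $\frac1{10}$ of the identity on the vectors fixed by $K_0\cap M$. Let $f_0$ be bi-invariant under $K_0$, supported in $\omega$, and of integral $1$.

Call a smooth $K_0$-fixed vector $w$ of $\pi$ *good* if $w(1)\ne0$ and $\|w(x)-w(1)\|\le\frac1{10}\|w(1)\|$ for all $x\in a^{-1}\bar\omega a$. This set is arbitrarily small when $a$ is far from the walls. A vector of one of the given types is then good, once translated so that its maximum on the maximal compact subgroup is attained at $1$.

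If $w$ is good, then $\|\chi(a)^{-1}w(ga)-w(1)\|\le\frac14\|w(1)\|$ for $g\in\omega^2$. Put $w'=\chi(a)^{-1}\pi(f_0)\pi(a)w$, so that
$$w'(x)=\int\chi(a)^{-1}w(ga)f_0(x^{-1}g)\,dg.$$
Then $\|w'(1)\|\ge\frac34\|w(1)\|$. For $x\in\omega$ we also have $\|w'(x)-w'(1)\|\le2\|w(1)\|\,\|f_0(x^{-1}\cdot)-f_0\|_1$. So $w'$ is good, and we may iterate. The map $w\mapsto(\pi(f_0)w)(1)$ is continuous for the Hilbert norm of $\pi$. Hence the spectral radius is at least $\frac34|\chi(a)|$.

### 6.3 The theorem

**Theorem.** *Suppose that we are in case (A) or case (H), and let $\varepsilon>0$. For every open subgroup $H\subset K$, of index $V$, the following hold.*

*(i) For $1\le X\le V$, we have $\mathcal N(H,X)\ll_\varepsilon V^\varepsilon X$.*

*(ii) For every bounded set $\mathcal A$ and every $p\ge2$, we have*
$$\sum_{\pi\in\mathcal A,\ p(\pi)\ge p}m(\pi,\Gamma_H)\ll_{\mathcal A,\varepsilon}V^{2/p+\varepsilon}.$$

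For (i), apply the corollary of 6.1 to the indicator function $f$ of $B(CX^{1/2})$. The Cartan decomposition shows that $f*f^*\gg1$ on $B(X)$, and we may take $\|f'\|_2^2\ll X^{1+\varepsilon}$.

For (ii) with $p=2$, apply the corollary to a fixed approximate identity. Suppose $p>2$. Take $f_0$ as in 6.2, and a bi-invariant $f_1\in C_c(G_S)$ with $f_1\ge f_0$. Choose $R$ large in terms of $f_1$ and $\varepsilon$. It suffices to count the $\pi$ attached to one of the elements $a$. Put
$$f=(f_0*\delta_a)^{*j}*f_0,\qquad f'=(f_1*\delta_a)^{*j}*f_1.$$
The function $f$ is supported in $B(C\|a\|^{j(1+\varepsilon)})$. We take $j$ maximal with $\|a\|^{2j(1+\varepsilon)}\le V$. The bi-invariant average of $\delta_a$ has norm $\Xi(a)$ on $L^2(G_S)$. So
$$\|f'\|_2^2\ll\big(\|f_1\|_1\Xi(a)\big)^{2j}\preccurlyeq V^{-1}.$$
By the corollary of 6.1, $\sum_\pi m(\pi,\Gamma_H)\|\pi(f)\|^2\preccurlyeq1$.

On the other hand, $\pi(f)\pi(a)$ is the $(j+1)$-th power of $\pi(f_0)\pi(a)$. For the representations being counted, 6.2 therefore gives
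$$\|\pi(f)\|^2\ge\|a\|^{-2(j+1)(2/p+\varepsilon)}\gg V^{-2/p-\varepsilon}.$$
This proves (ii), after renaming $\varepsilon$.

### 6.4 Some consequences

We first return to the representations of [MW]. Suppose that $G(F_v)=SL_n(F_v)$ at a place $v$ above $S$, and that the largest exponent in the Langlands data of $\pi_v$ is at least $\theta>0$. The corresponding leading exponent gives $1-2/p(\pi)\ge2\theta/(n-1)$. So, in a bounded set, these $\pi$ have total multiplicity
$$\ll V^{1-\frac{2\theta}{n-1}+\varepsilon}.$$
A factor $Sp(b,St(a,\rho))$ gives the exponent $\frac{n-b}{n-1}+\varepsilon$. The bound applies equally to any exceptions to the Ramanujan conjecture.

Next take $S=\{\infty\}$ and $\Gamma_K$ torsion-free. Let $M_H$ be the locally symmetric manifold attached to $\Gamma_H$. For real hyperbolic space of dimension $m$, the representations with cohomology in degree $i<(m-1)/2$ have $2/p(\pi)=2i/(m-1)$. For complex hyperbolic space of complex dimension $m$, those with cohomology in degree $i<m$ have $2/p(\pi)\le i/m$. Matsushima's formula gives the bounds predicted in [SX], now for all congruence covers.

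**Corollary.** *For every $H$ and in these degrees,*
$$b_i(M_H)\ll\operatorname{vol}(M_H)^{\frac{2i}{m-1}+\varepsilon}\quad\text{in the real case (triality excluded),}$$
$$b_i(M_H)\ll\operatorname{vol}(M_H)^{\frac im+\varepsilon}\quad\text{in the complex case.}$$

Finally, for $S=\{\infty\}$, part (i) of the theorem is the weak injective radius property of Golubev and Kamber. They conjectured it for all congruence subgroups in [GK, §2].
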